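\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{re}[thm]{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sch}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bw}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Linear syzygy bounds for factor analysis]{Linear syzygy bounds for factor analysis and off-diagonal tensors of bounded rank}
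\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the minimal $p$-th syzygies of the Gaussian $k$-factor model on $n$ observed variables have degree at most $Cp$, and that its Castelnuovo--Mumford regularity is at most $Cn$, where $C$ depends only on $k$. Bounds of the same form hold, in characteristic zero, for all finitely generated graded FI-modules over rings of off-diagonal tensors of bounded rank. Such modules therefore have equivariant free resolutions with finitely generated terms, although the ambient polynomial ring is not Noetherian up to symmetry. This extends the stabilization of syzygies, proved by Nagel and R\"omer for variables with one index, to variables with any number of indices.

The proof degenerates the rings in question to quotients of tensor products of {\em partial Pl\"ucker algebras}. Near any given multidegree, a partial Pl\"ucker algebra agrees with a simpler subalgebra, which is determined by a colouring of the indices with boundedly many colours. Since Koszul homology only sees nearby multidegrees, the bounds follow by induction.
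\end{abstract}

\maketitle

\section{Introduction and main result}\label{sec:Intro}

Many varieties in statistics come in sequences whose $n$-th member is stable under the symmetric group on $n$ letters. A basic example is the {\em Gaussian $k$-factor model} \cite{DSS}, the Zariski closure of the set of $n\times n$ matrices $Z^TZ+D$ with $Z$ of size $k\times n$ and $D$ diagonal. One would like to know whether the free resolutions of such a sequence are described, in each homological degree, by finitely many patterns. If every coordinate carries at most one index, then they are. In that case the ambient ring is Noetherian up to symmetry \cite{Cohen,AH,HS}, syzygies of every order stabilize \cite[Theorems 7.1 and 7.7]{NR}, and the regularity grows at most linearly in $n$ \cite{LNNR}.

With two or more indices the ambient ring is no longer Noetherian, and resolutions with finitely generated terms need not exist; see \cite{FN} for a discussion and for some explicit resolutions. For monomial parametrizations, the ideals are finitely generated up to symmetry \cite{DEKL} and have finite equivariant Gr\"obner bases \cite{Krone}. Such a basis is also known for the two-factor model \cite{BD}. In these cases the Taylor resolution bounds the degrees of all syzygies. For general polynomial parametrizations, and for the factor model with $k\geq 3$, the published finiteness results that we know of are set-theoretic \cite{Draisma,DEFM}. The uniform syzygy theorems of \cite{Snowden,Sam} concern families with general linear symmetry, which the factor model does not have.

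In this paper we solve the stabilization problem for syzygies of all these parametrized varieties in characteristic zero, with degree bounds of optimal order.

Throughout, $K$ is a field of characteristic zero, $\NN=\{0,1,2,\ldots\}$, and $[n]=\{1,\ldots,n\}$. Fix finitely many symbols $y$, each with an {\em order} $m\in\NN$ and a positive degree. Let $S_n$ be the graded polynomial ring over $K$ in the variables $y_{x_1\cdots x_m}$, where $y$ runs through the symbols and $x_1,\ldots,x_m$ are {\em distinct} elements of $[n]$. Injections $[n]\to[n']$ induce homomorphisms $S_n\to S_{n'}$, so that $S$ is an FI-algebra in the sense of \cite{NR}. An {\em FI-module} over $S$ is a sequence of $S_n$-modules $M_n$ with compatible, functorial maps $M_n\to M_{n'}$ for all injections. For an {\em OI-module}, only increasing injections are used. A finitely generated {\em free} FI-module is a finite direct sum of modules whose $n$-th term has the injections $[v]\to[n]$ as an $S_n$-basis.

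A {\em block} of $y$ is its restriction to $X_1\times\cdots\times X_m$, where $X_1,\ldots,X_m\subseteq[n]$ are pairwise disjoint. The $s$-th {\em flattening} of the block is the matrix with rows labelled by $X_s$ and columns labelled by $\prod_{t\neq s}X_t$. For $k\geq1$, let $J_k\subseteq S$ be the ideal generated by the $(k+1)\times(k+1)$-minors of all flattenings of all blocks. Finally, for a graded $S_n$-module $M_n$, let $t_p(M_n)$ be the largest degree in which $\Tor_p^{S_n}(M_n,K)$ is non-zero.

\begin{thm}[Main Theorem]\label{thm:main}
Let $M$ be a finitely generated graded FI-module or OI-module over $S$ that is annihilated by $J_k$ for some $k$. Then there is a constant $C$ with the following properties.
\begin{itemize}
\item[(a)] For all $n$ and $p$ we have $t_p(M_n)\leq C(p+1)$.
\item[(b)] If all variables have degree $1$, then $\reg M_n\leq C(n+1)$ for all $n$.
\end{itemize}
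\end{thm}

Neither the orders of growth nor the hypotheses can be improved, in the following sense.

\begin{enumerate}
\item The ring $K[y_1,\ldots,y_n]/(y_1^2,\ldots,y_n^2)$ has $t_p=2p$ for $p\leq n$, and it has regularity $n$.

\item Both parts fail without the rank condition. The quotient of $K[y_{ij}\mid i\neq j]$ by the squares of the variables has regularity $n(n-1)$. In Example~\ref{ex:theta} we give an ideal, generated by one orbit of quadrics, for which $t_2$ is unbounded. Thus finiteness of higher syzygies does not follow from finite generation of the ideal.

\item In characteristic $2$, the algebra generated by the $2\times2$-minors of a generic $2\times\NN$ matrix is not Noetherian up to symmetry. This is a result of Krasilnikov, reported in \cite[Section 1]{DEKL}. The proof of the next corollary then shows that (a) fails in that characteristic.
\end{enumerate}

For parametrized varieties the rank condition is automatic.

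\begin{cor}\label{cor:main}
Let $B$ be a quotient of an FI-algebra of the form
\[ n\mapsto K[u_1,\ldots,u_g][z_{jx}\mid j\in[r],\ x\in[n]], \]
and let $\phi:S\to B$ be a morphism of FI-algebras. Then $\ker\phi$ is finitely generated, and $\im\phi$ has a resolution by finitely generated free FI-modules over $S$. If $\ker\phi$ is homogeneous, then $\im\phi$ satisfies the bounds of the Main Theorem, and each $\Tor_p^S(\im\phi,K)$ is a finitely generated FI-module over $K$.
\end{cor}

\begin{proof}[Proof of the Corollary, assuming the Main Theorem]
Choose $k$ such that every $\phi(y_{1\cdots m})$ is a linear combination of at most $k$ monomials. Then $\phi$ maps each block to a sum of $k$ decomposable tensors, so $J_k\subseteq\ker\phi$. This observation is from \cite{DEFM}.

Suppose that $\ker\phi$ is homogeneous, so that the Main Theorem applies to $\im\phi$. Call a non-negatively graded FI-module $N$ over $S$ {\em finite} if each of its graded pieces is a finitely generated FI-module over $K$, and $\sup_n t_p(N_n)<\infty$ for each $p$. Then $\im\phi$ is finite. A finite module is generated by finitely many of its graded pieces, so it is a quotient of a finitely generated graded free module. The kernel of such a quotient map is again finite. This follows from the long exact sequence for $\Tor$, and from the fact that submodules of finitely generated FI-modules over $K$ are finitely generated \cite{CEF}. Starting from $S\to\im\phi$ and iterating, we obtain the resolution. Tensoring it with $K$ proves the statement on $\Tor_p$.

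In general, give all variables degree $1$ and homogenize $\ker\phi$ with a new variable $t$ of order $0$. The resulting ideal still contains $J_k$, so the preceding argument applies to it. Now set $t=1$, which is an exact operation on graded modules.
\end{proof}

We list three applications.

\begin{enumerate}
\item The ideal $I_{n,k}$ of the $k$-factor model is the kernel of the map
\[ \sigma_{ij}\mapsto\sum_{l=1}^k z_{li}z_{lj}+\delta_{ij}d_i \qquad (1\leq i\leq j\leq n). \]
Use one symbol of order $1$ for the diagonal and one of order $2$ for the other entries. By Lemma~\ref{lm:basic}(i) below, identifying $\sigma_{ij}$ with $\sigma_{ji}$ does no harm. Hence there is a constant $C=C(k)$ such that the coordinate ring has $t_p\leq Cp$ and regularity at most $Cn$. The ideal is homogeneous for the $\ZZ^n$-grading that counts indices, so the minimal $p$-th syzygies can be chosen to involve at most $2Cp$ observed variables each. Each graded Betti number is eventually a polynomial in $n$, as it is the dimension of a finitely generated FI-module \cite{CEF}. The special case $p=1$ is the finiteness statement asked for in \cite[Question 29]{DSS}.

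\item A sum of equivariant parametrizations, taken in separate sets of parameters, is again an equivariant parametrization. So the bounds hold for all secant varieties of the projective toric varieties of \cite{DEKL}. Examples are mixtures of the hierarchical models in the Independent Set Theorem \cite{HS}, and the secant varieties of hypersimplices, which are parametrized by $y_{x_1\cdots x_m}\mapsto\sum_{l=1}^k z_{lx_1}\cdots z_{lx_m}$. The first step of the resolution in Corollary~\ref{cor:main} is the kernel conjecture of \cite[Section 1.1]{DEFM}, for fields of characteristic zero.

\item Suppose that all variables have degree $1$ and that $\ker\phi$ is homogeneous. Then there is an $r_0$ such that the $r$-th Veronese subring of $A_n:=(\im\phi)_n$ is Koszul for all $r\geq r_0$ and {\em all} $n$. Indeed, by part (a) and Lemma~\ref{lm:change} below, the top degree $\tau_q$ of $\Tor_q^{A_n}(K,K)$ is at most $C(q+1)$. By Backelin's theorem \cite{Backelin}, the $r$-th Veronese subring is Koszul once $r\geq\sup_{q\geq2}(\tau_q-1)/(q-1)$. So $r_0=3C$ works. This application needs the linearity in (a), and not merely a bound for each $p$.
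\end{enumerate}

The paper proceeds as follows. In Section~\ref{sec:Reduction} we reduce the Main Theorem to a statement on partial Pl\"ucker algebras, using the filtration by highest weights of Popov and Grosshans \cite{Popov,Grosshans}. In Section~\ref{sec:Colouring} we show that each multidegree of such an algebra lies in a simpler subalgebra. For this we set apart the boundedly many indices that carry a fixed fraction of the total degree, a device used for matching monoids in \cite[Section 4]{DEKL}. Section~\ref{sec:Syzygies} proves the syzygy bound by induction. Its base case combines Higman's Lemma with the Reynolds operator, as does the finiteness proof for chirality varieties in \cite{Draisma}. Section~\ref{sec:Regularity} treats regularity, and Section~\ref{sec:Example} contains the example announced above.

\section{Reduction to partial Pl\"ucker algebras}\label{sec:Reduction}

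Betti numbers do not change under field extension, so from now on $K$ is algebraically closed. A {\em graded ring} is a commutative $K$-algebra $A$ generated by a finite family $E$ of homogeneous elements of positive degree. We allow repetitions and zeros in $E$, each member having a specified degree, and we write $K[E]$ for the polynomial ring on $E$. All modules are graded. We write
\[ H_p(E;M)=\Tor_p^{K[E]}(M,K),\qquad H^i(E;M)=\Ext^i_{K[E]}(K,M) \]
for the homology of the Koszul complexes $\bw^\bullet E\otimes M$ and $\Hom(\bw^\bullet E,M)$, and we use the same notation for subfamilies of $E$. For a graded vector space $V$, let $\tp V$ be the largest degree in which $V$ is non-zero, with $\tp0=-\infty$. Let $a(M):=\max_i\tp H^i_{A_+}(M)$ be the top degree of local cohomology. It does not change when $M$ is regarded as a module over a graded ring that surjects onto $A$. We need the following standard facts.

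\begin{lm}\label{lm:basic}
Let $M$ be a finitely generated module over a graded ring $A$ with generating family $E$.
\begin{itemize}
\item[(i)] If $\tilde E\supseteq E$ is a generating family with degrees at most $\delta$, then
\[ \tp H_p(E;M)\leq\tp H_p(\tilde E;M)\leq\max_{q\leq p}\bigl(\tp H_q(E;M)+\delta(p-q)\bigr). \]

\item[(ii)] If $E=E_1\sqcup E_2$, then $H_p(E;M)$ is filtered by subquotients of the spaces $\bw^rE_2\otimes H_{p-r}(E_1;M)$, and $H^i(E;M)$ is filtered by subquotients of the spaces $\Hom(\bw^rE_2,H^{i-r}(E_1;M))$. These filtrations respect any further grading for which $E$ and $M$ are homogeneous.

\item[(iii)] We have $a(M)=\max_i\tp H^i(E;M)$. If $M\neq0$, then the maximum is attained for some $i\leq\dim M$.

\item[(iv)] Write $M=F/N$ with $F$ finitely generated and free over $K[E]$. Assign weights in a totally ordered abelian group to the variables and to a homogeneous basis of $F$. For homogeneous $f$, let $\ini f$ be its part of largest weight. Let $\ini N$ be the span of the $\ini f$ with $f\in N$, and put $\bar M:=F/\ini N$. Then
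\[ \tp H_p(E;M)\leq\tp H_p(E;\bar M),\quad a(M)\leq a(\bar M),\quad \dim M=\dim\bar M. \]
If a homogeneous $f\in K[E]$ annihilates $M$, then $\ini f$ annihilates $\bar M$.
\end{itemize}
\end{lm}

\begin{proof}
(i) After a graded change of variables the new variables act as zero. Hence $H_\bullet(\tilde E;M)\cong H_\bullet(E;M)\otimes\bw^\bullet(\tilde E\setminus E)$.

(ii) Filter the Koszul complexes by the number of factors from $E_2$.

(iii) Let $\mathfrak m=K[E]_+$. The module $H^i_{\mathfrak m}(M)$ is the direct limit of the modules $\Ext^i(K[E]/\mathfrak m^t,M)$, and $K[E]/\mathfrak m^t$ is filtered by copies of $K$ in non-negative degrees. So $\tp H^i_{\mathfrak m}(M)\leq\tp H^i(E;M)$. Conversely, the spectral sequence $H^j(E;H^i_{\mathfrak m}(M))\Rightarrow H^{i+j}(E;M)$ shows that all Koszul cohomology lies in degrees at most $a(M)$. Finally, $H^i_{\mathfrak m}(M)=0$ for $i>\dim M$.

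(iv) In each degree the two Koszul complexes of $M$ are finite-dimensional and filtered by weight, and the associated graded complexes are those of $\bar M$. Together with (iii), this gives the inequalities. The modules $M$ and $\bar M$ have the same Hilbert function. For the last statement, multiply the basis of $F$ by $f$.
\end{proof}

Our induction will add colours to the indices, so we work in the following setting; compare \cite{SS}. A {\em word} is a finite totally ordered set $X$ of {\em positions}, each labelled by a letter. Let $\cC$ be an arbitrary set of words over a finite alphabet. We regard $\cC$ as a category whose morphisms are the injections that preserve order and letters. The set of all words in one letter gives the category OI.

A {\em $\cC$-algebra} is a functor $A$ from $\cC$ to graded rings for which there are finitely many natural maps $X^v\to A(X)_\delta$, with $v\geq0$ and $\delta>0$, whose values generate each $A(X)$. An $A$-module is a functorial family of $A(X)$-modules $M(X)$. We call it {\em finitely generated} if it is generated by the values of finitely many natural maps $X^v\to M(X)_d$ with $d\geq0$. Both notions are preserved when we pull back along a functor that forgets part of the labelling. After a shift of degrees, the module in the Main Theorem is finitely generated over OI in this sense: a generator in $M_v$ defines a map on increasing $v$-tuples, which we extend by zero.

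We call $M$ {\em linearly bounded} if there is a constant $C$ such that
\[ \tp H_p(E(X);M(X))\leq C(p+1)\qquad\text{for all }X\in\cC\text{ and all }p. \]
Here the $E(X)$ are generating families of the $A(X)$ whose degrees are bounded independently of $X$. By Lemma~\ref{lm:basic}(i), applied to the union of two such families, the property does not depend on their choice. In particular, it does not change when we replace $A$ by a $\cC$-algebra that surjects onto it.

\begin{de}
Let $\Gamma$ be a graph without loops on a finite set $L$ of {\em labels}, and let $w\in\NN$. A set or tuple of elements of $L\times X$ is {\em admissible} if it contains no two elements $(l,x)$ and $(l',x)$ with the same position and with $l,l'$ adjacent in $\Gamma$. The {\em partial Pl\"ucker algebra} $P_{w,\Gamma}(X)$ of {\em width} $w$ has one generator $e_I$ for each admissible $I\in(L\times X)^w$. All generators have the same positive degree, which is part of the data. The relations state that $e_I$ is alternating in the entries of $I$ and, if $w\geq1$, that
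\begin{equation}\label{eq:exchange}
e_{\xi_1\cdots\xi_w}\,e_{\eta_1\cdots\eta_w}
=\sum_{j=1}^w e_{\eta_j\xi_2\cdots\xi_w}\,
e_{\eta_1\cdots\eta_{j-1}\xi_1\eta_{j+1}\cdots\eta_w}
\end{equation}
whenever the set $\{\xi_1,\ldots,\xi_w,\eta_1,\ldots,\eta_w\}$ is admissible. We call $P_{w,\Gamma}$ {\em full} if $w=0$ or $\Gamma$ has no edges. A {\em Pl\"ucker product} is a finite tensor product of partial Pl\"ucker algebras.
\end{de}

Injections preserve and reflect admissibility. Setting $e_I:=0$ for inadmissible $I$, we therefore see that Pl\"ucker products are $\cC$-algebras for every $\cC$. Sections~\ref{sec:Colouring}--\ref{sec:Regularity} prove the following statement.

\begin{prop}\label{prop:key}
Let $M$ be a finitely generated module over a Pl\"ucker product, on any category of words $\cC$. Then
\begin{itemize}
\item[(a)] $M$ is linearly bounded, and
\item[(b)] there is a constant $C$ such that $a(M(X))$ and $\dim M(X)$ are at most $C(|X|+1)$ for all $X\in\cC$.
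\end{itemize}
\end{prop}

\begin{prop}\label{prop:reduction}
Proposition~\ref{prop:key} implies the Main Theorem.
\end{prop}

\begin{proof}
We construct generators of $S/J_k$ that satisfy the relations of a Pl\"ucker product up to terms of lower weight. A symbol of order $0$ serves as the generator of a factor of width $0$. Now fix a symbol $y$ of order $m\geq1$.

{\em Step 1: highest weights.} For a tuple $V=(V_1,\ldots,V_m)$ of finite-dimensional vector spaces, let $R(V)$ be the quotient of $\Sym(V_1\otimes\cdots\otimes V_m)$ by the $(k+1)\times(k+1)$-minors of the $m$ flattenings. For a tuple $\lambda=(\lambda^1,\ldots,\lambda^m)$ of partitions, write $\Sch_\lambda(V):=\bigotimes_s\Sch_{\lambda^s}(V_s)$ for the product of Schur functors. Polynomial functors in characteristic zero are semisimple, so
\[ R=\bigoplus_\lambda\Sch_\lambda\otimes W_\lambda \]
for certain multiplicity spaces $W_\lambda$. By the Cauchy formula, $W_\lambda=0$ unless each $\lambda^s$ has at most $k$ parts. Write $\mu\leq\lambda$ if each $\mu^s$ has the same size as $\lambda^s$ and is dominated by it. The function $\hgt\lambda:=-\sum_{s,j}j\lambda^s_j$ is additive, and $\mu<\lambda$ implies $\hgt\mu<\hgt\lambda$.

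If a reductive group acts on a finitely generated algebra, then the invariants of a maximal unipotent subgroup form a finitely generated algebra \cite[Theorem 9.4]{Grosshans}. So the algebra spanned by the highest weight vectors in $R(K^k,\ldots,K^k)$ is generated by finitely many highest weight vectors $f_1,\ldots,f_g$ of positive degree. Let $\lambda_1,\ldots,\lambda_g$ be their weights.

Let $L_i$ be the set of all columns of the $m$ Young diagrams in $\lambda_i$, in some fixed order. For $l\in L_i$, let $|l|$ be its length and let $s(l)\in[m]$ be the number of the diagram containing it. The functor
\[ \Lambda_i(V):=\bigotimes_{l\in L_i}\bw^{|l|}V_{s(l)} \]
is the direct sum of one copy of $\Sch_{\lambda_i}$ and of functors $\Sch_\mu$ with $\mu<\lambda_i$. Given ordered bases of the $V_s$, let $v_i\in\Lambda_i(V)$ be the tensor product, over all $l$, of the wedge of the first $|l|$ basis vectors of $V_{s(l)}$. This is a highest weight vector of weight $\lambda_i$. Hence there is a natural transformation $\psi_i:\Lambda_i\to R$ that sends $v_i$ to $f_i$ when $V=(K^k,\ldots,K^k)$. For all $V$ and $\mu$ we have
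\begin{equation}\label{eq:span}
\Sch_\mu(V)\otimes W_\mu\ \subseteq
\sum_{\lambda_{i_1}+\cdots+\lambda_{i_t}=\mu}
\psi_{i_1}(\Lambda_{i_1}(V))\cdots\psi_{i_t}(\Lambda_{i_t}(V)).
\end{equation}
Indeed, the right-hand side is a subfunctor of $R$ whose value at $(K^k,\ldots,K^k)$ contains all highest weight vectors of weight $\mu$, and these vectors form a copy of $W_\mu$.

{\em Step 2: generators.} Let $w_i:=\sum_{l\in L_i}|l|$, and let $\Gamma_i$ be the graph on $L_i$ in which $l$ and $l'$ are adjacent when $s(l)\neq s(l')$. A subset of $L_i\times[n]$ is admissible if and only if there are pairwise disjoint $X_1,\ldots,X_m\subseteq[n]$ with $x\in X_{s(l)}$ for all of its elements $(l,x)$.

Let $I$ be an admissible $w_i$-tuple. Choose such sets $X_s$, and put $V_s:=K^{X_s}$. The entries of $I$ are basis vectors of $\bigoplus_lV_{s(l)}$, and $\Lambda_i(V)$ is a natural direct summand of $\bw^{w_i}(\bigoplus_lV_{s(l)})$. Let $u_I\in\Lambda_i(V)$ be the component of the wedge of the entries of $I$. For fixed $X_1,\ldots,X_m$, the elements $u_I$ span $\Lambda_i(V)$. The block of $y$ on $X_1\times\cdots\times X_m$ defines a homomorphism $R(V)\to(S/J_k)_n$. We introduce a variable $e^{(i)}_I$ of weight $\hgt\lambda_i$ and map it to the image of $\psi_i(u_I)$, giving it the corresponding degree. By naturality this image can be computed with the smallest possible sets $X_s$. So it does not depend on the choice of the $X_s$, and it is compatible with injections.

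Let $E(n)$ consist of these variables, for all $y$, $i$ and $I$, together with the symbols of order $0$. For each $y$ one of the $f_i$ is linear, and the corresponding $e^{(i)}_I$ give all $y_{x_1\cdots x_m}$ up to a non-zero scalar. Hence $E(n)$ generates $(S/J_k)_n$.

{\em Step 3: relations.} The alternating relations clearly hold in $S/J_k$. Let $\rho$ be the difference of the two sides of a relation \eqref{eq:exchange} for $P_{w_i,\Gamma_i}$. Because the union of the two tuples is admissible, one choice of $X_1,\ldots,X_m$ serves all variables in $\rho$. Substituting $u_I$ for $e^{(i)}_I$, we obtain an element $\bar\rho\in\Sym^2\Lambda_i(V)$, which we view as a quadratic form on $\Lambda_i(V)^*$.

Let $Z\subseteq\Lambda_i(V)^*$ be the set of tensors $\bigotimes_l\omega_l$ in which each $\omega_l$ is a wedge of $|l|$ linear forms. At such a point the $u_I$ evaluate to the maximal minors of a block diagonal matrix. These satisfy \eqref{eq:exchange}, so $\bar\rho$ vanishes on $Z$. The quadrics vanishing on $Z$ form a $\prod_s\GL(V_s)$-module $Q$. If $\Lambda_i(V)\neq0$, then $v_i^2$ spans the weight space of weight $2\lambda_i$ in $\Sym^2\Lambda_i(V)$, and it does not vanish on $Z$. Therefore every constituent $\Sch_\mu(V)$ of $Q$ has $\mu<2\lambda_i$.

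By \eqref{eq:span}, $\rho$ now has the same image in $(S/J_k)_n$ as a homogeneous polynomial $\rho'\in K[E(n)]$ of the same degree, all of whose monomials have weight less than $2\hgt\lambda_i$. If $\rho\neq0$, then $\rho=\ini(\rho-\rho')$.

{\em Step 4: degeneration.} Write $M=F/N$, where $F_n$ is the free $K[E(n)]$-module on a finite disjoint union of sets $[n]^v$. Give the basis weight $0$. Increasing injections preserve weights, so $\bar M=F/\ini N$ is an OI-module. By Step 3 and Lemma~\ref{lm:basic}(iv), it is a finitely generated module over a Pl\"ucker product. Proposition~\ref{prop:key} and Lemma~\ref{lm:basic}(iv) show that $M$ is linearly bounded, which is part (a). They also show that $a(M_n)$ and $\dim M_n$ grow at most linearly in $n$. In the standard grading we have $\reg M_n\leq a(M_n)+\dim M_n$, and this gives part (b).
\end{proof}

\section{Generators near a fixed multidegree}\label{sec:Colouring}

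Fix $P=P_{w,\Gamma}$ with $w\geq1$. The {\em content} of $e_I$ is the vector in $\NN^X$ that counts the entries of $I$ at each position. The defining relations are homogeneous for the content, so $P(X)=\bigoplus_\alpha P(X)_\alpha$. For $\alpha\in\ZZ^X$ and $X'\subseteq X$, write $\alpha(X'):=\sum_{x\in X'}\alpha_x$. A product of $d$ generators has $\alpha(X)=wd$.

Let $\Omega:=[4w^2]$ be a set of {\em colours}. A {\em colouring} of $X$ is a map $c:X\to\Omega\cup\{\star\}$ that takes the value $\star$ fewer than $4w^2$ times. The positions with value $\star$ are called {\em heavy}; they have no colour.

\begin{lm}\label{lm:colour}
For every $\alpha\in\NN^X$ with $\alpha(X)=wd$ there is a colouring $c$ such that $\alpha(c^{-1}(\gamma))\leq d/(2w)$ for all $\gamma\in\Omega$.
\end{lm}

\begin{proof}
We may assume that $d>0$. Declare $x$ heavy if $\alpha_x>d/(4w)$. There are fewer than $4w^2$ such positions. Run through the other positions in order, and give them the current colour until its total exceeds $d/(4w)$. Then pass to the next colour. Each total is at most $d/(2w)$, and we pass to the next colour fewer than $4w^2$ times.
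\end{proof}

Fix a colouring $c$. A {\em clash} in a tuple $I$ is a pair of entries $(l,x),(l',x')$ with $l,l'$ adjacent in $\Gamma$ and $c(x)=c(x')\in\Omega$. An admissible tuple is {\em good} if it has an entry in a heavy position, or if it has no clash. Otherwise it is {\em bad}. Let $P^c(X)\subseteq P(X)$ be the subalgebra generated by the $e_I$ with $I$ good. Finally, call $\beta\in\NN^X$ with $\beta(X)=wb$ {\em balanced} for $c$ if $b=0$, or if $\beta(c^{-1}(\gamma))<b/w$ for all $\gamma\in\Omega$. Thus $\alpha$ is balanced for the colouring in Lemma~\ref{lm:colour}.

\begin{lm}\label{lm:exchange}
If $\beta$ is balanced for $c$, then $P(X)_\beta=P^c(X)_\beta$.
\end{lm}

\begin{proof}
Consider a product of $b$ generators with content $\beta$. We show that it lies in $P^c(X)$, by induction on the total number of clashes in its factors. If all factors are good, there is nothing to prove. Otherwise let $e_I$ be a bad factor. After reordering $I$, we may assume that its first entry $\xi_1$ belongs to a clash.

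No entry of $I$ is heavy, and at most $w$ colours occur in $I$. As $\beta$ is balanced, fewer than $b$ factors have an entry in one of these colours. Let $e_J$ be a factor with no such entry. Then $I$ and $J$ have no position in common, so their union is admissible, and we may rewrite $e_Ie_J$ using \eqref{eq:exchange}. In each resulting term, $\xi_1$ has been exchanged with an entry $\eta_j$ of $J$. This creates no clash: the colour of $\xi_1$ does not occur in $J$, and $\eta_j$ is heavy or has a colour that does not occur in $I$. It destroys at least one clash, so the induction hypothesis applies to each term.
\end{proof}

For $0\leq h<4w^2$, let $\cC_h$ be the set of pairs $(X,c)$, where $X\in\cC$ and $c$ is a colouring with exactly $h$ heavy positions. This is a set of words over a larger finite alphabet. We identify the heavy positions, in their order, with $[h]$. Morphisms in $\cC_h$ respect this identification, and they preserve and reflect goodness. So $(X,c)\mapsto P^c(X)$ is a $\cC_h$-algebra, which we denote by $P^c$.

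\begin{lm}\label{lm:cover}
The $\cC_h$-algebra $P^c$ is a quotient of a Pl\"ucker product in which every factor is full or has width less than $w$.
\end{lm}

\begin{proof}
We define finitely many natural homomorphisms to $P^c$. In each case, the generators of the source get the same degree as those of $P$.

First, let $I_0\in(L\times[h])^r$ be an admissible tuple of heavy entries, where $1\leq r\leq w$. Define $P_{w-r,\Gamma}\to P^c$ by sending $e_I$ to $e_{(I,I_0)}$ if $I$ has no heavy entry, and to $0$ otherwise. The alternating relations are respected. Consider a relation \eqref{eq:exchange} for tuples $I$ and $J$. If one of them has a heavy entry, then every term maps to $0$. If not, then the union of $I$, $J$ and $I_0$ is admissible, and the relation maps to the relation \eqref{eq:exchange} for $(I,I_0)$ and $(J,I_0)$. The additional terms of the latter vanish, because they contain a repeated entry of $I_0$.

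Second, let $\Theta\subseteq L\times\Omega$ be a set containing no two elements $(l,\gamma),(l',\gamma)$ with $l,l'$ adjacent. The set $X_\Theta:=\{(l,x)\mid(l,c(x))\in\Theta\}$ is admissible, and every $w$-tuple in it is good. Map the full algebra of width $w$ with label set $L$ to $P^c$ by sending $e_I$ to $e_I$ if $I$ lies in $X_\Theta$, and to $0$ otherwise. A relation all of whose entries lie in $X_\Theta$ holds in $P$. In any other relation, every term maps to $0$.

A good generator with a heavy entry lies in the image of a map of the first kind. Any other good generator lies in the image of a map of the second kind. So the tensor product of all these maps is surjective.
\end{proof}

\section{Syzygies over Pl\"ucker products}\label{sec:Syzygies}

In this section we prove Proposition~\ref{prop:key}(a). We use two classical facts. {\em Higman's Lemma} \cite{Higman} says that the finite words over a well-quasi-ordered alphabet are well-quasi-ordered, where one word is below another if it is letterwise below a subword of it. The {\em Taylor resolution} \cite[Chapter 4]{MS} shows that the quotient of a polynomial ring by monomials of degree at most $D$ has $\Tor_p$ in degrees at most $pD$. The next lemma is the Gr\"obner argument of \cite{Cohen,HS,NR,SS}, adapted to our categories.

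\begin{lm}\label{lm:widthone}
Let $B(X)=K[u_1,\ldots,u_g][z_{jx}\mid j\in[r],\ x\in X]$, where the variables have positive degrees that do not depend on $x$. Then every finitely generated $B$-module on $\cC$ is linearly bounded.
\end{lm}

\begin{proof}
Write the module as $F/N$, where $F(X)$ is free with basis a finite disjoint union $\bigsqcup_bX^{v_b}$. Order the monomials of $F(X)$ first by $b$, then lexicographically by the tuple in $X^{v_b}$, and then lexicographically by the exponents. For the last comparison, list the $u_i$ first, followed by the $z_{jx}$ in the lexicographic order of $(x,j)$. Morphisms in $\cC$ preserve this order, so they map leading monomials of $N(X)$ to leading monomials of $N(X')$.

Encode a monomial in $F(X)$ by the index $b$, the exponent vector of the $u_i$, and a word with positions $X$. The letter of this word at $x$ records the letter of $X$ at $x$, the set of places where $x$ occurs in the tuple, and the exponent vector of $(z_{jx})_j$. Compare exponent vectors componentwise, and compare all other data by equality. By the lemmas of Dickson and Higman, the codes are well-quasi-ordered. If one code is below another, then some morphism in $\cC$ maps the first monomial to a divisor of the second.

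It follows that there are finitely many leading monomials of $N$ such that every leading monomial is divisible by an image of one of them. So the initial modules of the $N(X)$ are generated in a degree that does not depend on $X$. Passing to the initial module can only increase graded Betti numbers, and the Taylor resolution finishes the proof.
\end{proof}

\begin{prop}\label{prop:base}
If all factors of the Pl\"ucker product $A$ are full, then every finitely generated $A$-module $M$ is linearly bounded.
\end{prop}

\begin{proof}
For each factor of width $w\geq1$ with label set $L$, take a generic matrix with $w$ rows and with columns labelled by $L\times X$. For each factor of width $0$, take one variable. Let $B(X)$ be the polynomial ring in all these variables. Let $G$ be the product of the groups $\SL_w$, acting on the rows. The first and second fundamental theorems for $\SL_w$ \cite[Theorems 2.6.A and 2.14.A]{Weyl} say that its invariants are generated by the maximal minors, subject to the alternating relations and \eqref{eq:exchange}. So $A=B^G$. After multiplying all degrees by a constant, we may assume that this is an equality of graded rings, and that the variables of $B$ have positive integer degrees.

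We first bound the syzygies of modules of covariants. For a suitable maximal unipotent subgroup $U\subseteq G$, the ring $B(X)^U$ is generated by two families \cite[Section 13]{Grosshans}. The first family $E$ consists of the maximal minors and the variables of width $0$, and it generates $A(X)$. The second family $E_1$ consists of the smaller minors that use an initial segment of the rows. The weight of each member of $E_1$ is a fundamental weight of $G$. The ideal of relations among $E\cup E_1$ has an initial ideal generated by squarefree quadratic monomials, and so does the ideal of relations among $E$ \cite[Theorem 14.6]{MS}. Let $\delta$ bound the degrees of all these generators.

Consider the minimal free resolution of $B(X)^U$ over $K[E\cup E_1]$. It is graded by the monoid of dominant weights, and by the Taylor resolution its $p$-th term is generated in degrees at most $2p\delta$. Let $\nu$ be a sum of $j$ fundamental weights. The part of weight $\nu$ of this resolution is a free resolution of $(B(X)^U)_\nu$ over $K[E]$. Its basis elements are old basis elements multiplied by at most $j$ members of $E_1$. Hence
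\begin{equation}\label{eq:covariants}
\tp H_p\bigl(E;(B(X)^U)_\nu\bigr)\leq\delta(2p+j).
\end{equation}

Now put $N:=B\otimes_AM$. This is a finitely generated $B$-module, the group $G$ acts on it through $B$, and $N^G=M$ by the Reynolds operator. The minimal free resolution of $N(X)$ over $B(X)$ can be chosen $G$-equivariant, with terms $B(X)\otimes T_q$ where $T_q=\Tor_q^{B(X)}(N(X),K)$. By Lemma~\ref{lm:widthone} we have $\tp T_q\leq C(q+1)$, with $C$ independent of $X$ and $q$.

The module $N(X)$ is generated by invariants of non-negative degree, and $T_q$ is a subquotient of its Koszul complex. So each irreducible summand $W$ of $T_q$ occurs in a tensor product of at most $C(q+1)$ defining representations of the factors of $G$. The highest weight $\nu$ of $W^*$ is therefore a sum of at most $C(q+1)$ fundamental weights. Moreover, $(B(X)\otimes W)^G\cong(B(X)^U)_\nu$ as $A(X)$-modules, with degrees shifted by the degree of $W$.

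Taking invariants gives a resolution of $M(X)$ by the modules $(B(X)\otimes T_q)^G$. Consequently $H_p(E;M(X))$ is filtered by subquotients of the spaces $H_{p-q}(E;(B(X)\otimes T_q)^G)$ with $q\leq p$. By \eqref{eq:covariants}, these lie in degrees at most
\[ C(q+1)+\delta\bigl(2(p-q)+C(q+1)\bigr), \]
which is bounded by a constant times $p+1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}(a)]
We prove the statement for all $\cC$ at once. We use induction, first on the largest width $w$ of a factor that is not full, and then on the number of non-full factors of that width. The base case is Proposition~\ref{prop:base}. Otherwise write the Pl\"ucker product as $A'\otimes P$, where $P$ has width $w\geq1$ and is not full. Let $E'$ and $E$ be the defining generators of $A'(X)$ and $P(X)$, and let $\delta$ be the degree of the members of $E$.

Give $E'$ and the generators of $M$ content $0$, and order $\ZZ^X$ lexicographically. A morphism $X\to X'$ induces an order-preserving injection $\ZZ^X\to\ZZ^{X'}$. Hence the degeneration in Lemma~\ref{lm:basic}(iv), with the content as weight, is functorial. It yields a module over $A'\otimes P$ again, since the defining relations are homogeneous for the content. So we may assume that $M$ is graded by content and generated in content $0$.

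For $(X,c)\in\cC_h$, let $M^c\subseteq M(X)$ be the $A'(X)\otimes P^c(X)$-submodule generated by the given generators of $M(X)$. Let $E^c\subseteq E$ be the family of good generators. The $M^c$ form a finitely generated module over $A'\otimes P^c$ on $\cC_h$. By Lemma~\ref{lm:cover}, the induction hypothesis applies to this module. As there are finitely many values of $h$, we find one constant $C$ such that
\begin{equation}\label{eq:IH}
\tp H_q(E'\cup E^c;M^c)\leq C(q+1)\qquad\text{for all }X,\ c\text{ and }q.
\end{equation}
From now on we fix $X$ and drop it from the notation. Subscripts on $M$ and $P$ denote content. Since $M_\beta=P_\beta M_0$, Lemma~\ref{lm:exchange} gives
\begin{equation}\label{eq:agree}
M_\beta=M^c_\beta\qquad\text{whenever $\beta$ is balanced for }c.
\end{equation}
Let $\alpha\in\NN^X$ with $\alpha(X)=wd$. We claim that $H_p(E'\cup E;M)_\alpha$ lies in degrees at most $(C+2\delta)(p+1)$.

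{\em Case 1: $d>2(p+1)$.} Choose $c$ for $\alpha$ as in Lemma~\ref{lm:colour}. By Lemma~\ref{lm:basic}(ii), it suffices to bound the degrees in the part of content $\alpha$ of
\[ \bw^r(E\setminus E^c)\otimes H_q(E'\cup E^c;M),\qquad q+r=p. \]
This part is computed from Koszul chains in homological degrees $q-1$, $q$ and $q+1$. Their coefficients lie in spaces $M_\beta$, where $\beta\in\NN^X$ is obtained from $\alpha$ by subtracting the contents of at most $p+1$ members of $E$. Such a $\beta$ has $\beta(X)=wb$ with $b\geq d-p-1>d/2$. Therefore
\[ \beta(c^{-1}(\gamma))\leq\alpha(c^{-1}(\gamma))\leq d/(2w)<b/w\qquad\text{for all }\gamma\in\Omega, \]
and $\beta$ is balanced. By \eqref{eq:agree} we may replace $M$ by $M^c$. Then \eqref{eq:IH} bounds the degree by $\delta r+C(q+1)$.

{\em Case 2: $d\leq2(p+1)$.} By Lemma~\ref{lm:basic}(ii), it suffices to bound the degrees in
\[ \bw^rE\otimes H_q(E';M_\beta),\qquad q+r=p,\quad\beta\in\NN^X,\quad\beta(X)=w(d-r). \]
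This time choose $c$ for $\beta$ as in Lemma~\ref{lm:colour}, so that $M_\beta=M^c_\beta$. The minimal free resolution of $M^c$ over $K[E'\cup E^c]$ is graded by $\NN^X$. Its part of content $\beta$ is a free resolution of $M_\beta$ over $K[E']$, whose basis elements are old basis elements multiplied by at most $d-r$ members of $E^c$. By \eqref{eq:IH},
\[ \tp H_q(E';M_\beta)\leq C(q+1)+\delta(d-r). \]
Adding $\delta r$ gives at most $C(p+1)+\delta d\leq(C+2\delta)(p+1)$. This proves the claim and completes the induction.
\end{proof}

\section{Regularity over Pl\"ucker products}\label{sec:Regularity}

Case 1 above works because Koszul homology in homological degree $p$ only involves contents at distance $O(p)$ from the given one. The same is true for Koszul cohomology. By Lemma~\ref{lm:basic}(iii), we need the latter only up to the dimension, which will turn out to be $O(|X|)$. We first pass from modules to rings, using a standard change of rings argument.

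\begin{lm}\label{lm:change}
Let $M$ be a finitely generated module over a graded ring $A$ with generating family $E$. Suppose that $\tp H_p(E;A)$ and $\tp H_p(E;M)$ are at most $C(p+1)$ for all $p$. Then $\tp\Tor_q^A(M,K)\leq C(q+1)$ for all $q$, and
\[ a(M)\leq a(A)+C(\dim A+1). \]
\end{lm}

\begin{proof}
Since $A_+$ annihilates Koszul homology, the change of rings spectral sequence reads
\[ \Tor_q^A(M,K)\otimes H_p(E;A)\Rightarrow H_{p+q}(E;M). \]
Consider a non-zero homogeneous element of $\Tor_q^A(M,K)$. Either it survives to a non-zero class in a quotient of $H_q(E;M)$, or it has a non-zero image in a subquotient of $\Tor^A_{q-p-1}(M,K)\otimes H_p(E;A)$ for some $p\geq1$. In the first case its degree is at most $C(q+1)$. In the second case, induction on $q$ bounds its degree by $C(q-p)+C(p+1)=C(q+1)$.

Now split the minimal free resolution of $M$ over $A$ into short exact sequences $0\to Z_{q+1}\to F_q\to Z_q\to0$, with $Z_0=M$. Then $\tp H^i_{A_+}(Z_q)$ is at most the maximum of $\tp H^i_{A_+}(F_q)$ and $\tp H^{i+1}_{A_+}(Z_{q+1})$. Local cohomology vanishes above $\dim A$. Hence $a(M)$ is at most the maximum of the $a(F_q)$ with $q\leq\dim A$, and $a(F_q)\leq a(A)+C(q+1)$.
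\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}(b)]
Call a module {\em small} if it satisfies the conclusion of (b), and call an algebra small if it is small as a module over itself. By part (a) and Lemma~\ref{lm:change}, every finitely generated module over a small Pl\"ucker product is small. Both $a$ and $\dim$ are additive on tensor products of graded rings; for $a$, this follows from Lemma~\ref{lm:basic}(iii) and the K\"unneth formula. So it suffices to show that each $P=P_{w,\Gamma}$ is small on each $\cC$.

Suppose first that $P$ is full. Then $\dim P(X)\leq w|L||X|+1$. As recalled in the proof of Proposition~\ref{prop:base}, the ring $P(X)$ degenerates to a Stanley--Reisner ring. By Hochster's formula \cite[Chapter 13]{MS}, the local cohomology of a Stanley--Reisner ring lies in non-positive degrees. Hence $a(P(X))\leq0$, and $P$ is small.

For general $P$ we use induction on $w$. By Lemma~\ref{lm:cover}, $P^c$ is a cyclic module over a small Pl\"ucker product on $\cC_h$. So there is a constant $C$ such that $a(P^c(X))$ and $\dim P^c(X)$ are at most $C(|X|+1)$ for all $X$ and $c$. By Lemmas~\ref{lm:colour} and~\ref{lm:exchange}, the vector space $P(X)$ is the sum of the finitely many $P^c(X)$. Comparing the growth of Hilbert functions, we get $\dim P(X)\leq C(|X|+1)$.

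Fix $X$ and drop it from the notation. Let $E$ be the family of generators of $P$, let $\delta$ be their degree, and let $E^c$ be the subfamily of good generators. By Lemma~\ref{lm:basic}(iii), there are $i\leq\dim P$ and $\alpha\in\ZZ^X$ such that
\[ H^i(E;P)_\alpha\neq0,\qquad\alpha(X)=wd,\qquad a(P)=\delta d. \]
If $d\leq(2w^2+1)(i+1)$, then the bound on $\dim P$ gives the required bound on $a(P)$. Assume that $d$ is larger.

A cochain of content $\alpha$ in $\Hom(\bw^jE,P)$ takes its values in spaces $P_\beta$, where $\beta$ is the sum of $\alpha$ and the contents of $j$ generators. Since there are non-zero cochains for $j=i$, there is a $\beta_0\in\NN^X$ with $\beta_0\geq\alpha$ and $\beta_0(X)=w(d+i)$. Choose $c$ for $\beta_0$ as in Lemma~\ref{lm:colour}. If $\beta\in\NN^X$ is the sum of $\alpha$ and the contents of $j\leq i+1$ generators, then for all $\gamma\in\Omega$ we have
\[ \beta(c^{-1}(\gamma))\leq\frac{d+i}{2w}+w(i+1)<\frac dw\leq\frac{d+j}{w}. \]
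So $\beta$ is balanced, and $P_\beta=P^c_\beta$ by Lemma~\ref{lm:exchange}.

By Lemma~\ref{lm:basic}(ii), we have $H^{i-r}(E^c;P)_{\alpha'}\neq0$ for some $r$, where $\alpha'$ is the sum of $\alpha$ and the contents of $r$ bad generators. The cochains that compute this space involve only the $P_\beta$ just considered. Hence $H^{i-r}(E^c;P^c)_{\alpha'}\neq0$ as well. Lemma~\ref{lm:basic}(iii) now gives
\[ a(P)=\delta d\leq\delta(d+r)\leq a(P^c)\leq C(|X|+1). \qedhere \]
\end{proof}

By Proposition~\ref{prop:reduction}, the Main Theorem is now proved.

\section{An example, and two remaining questions}\label{sec:Example}

Without the rank condition, even a single orbit of quadrics can have syzygies of unbounded degree.

\begin{ex}\label{ex:theta}
Let $S_n=K[u_i,y_{ij}\mid i,j\in[n],\ i\neq j]$ with the standard grading. Let $I_n$ be the ideal generated by the quadrics
\[ f_{ij}=u_iy_{ij}-u_jy_{ji}\qquad(i<j). \]
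We claim that $t_2(S_n/I_n)\geq n+2$ for $n\geq4$. The $f_{ij}$ are homogeneous in the $u$-variables. They are also homogeneous for the grading by edges of the complete graph, in which $y_{ij}$ and $y_{ji}$ both have degree $\{i,j\}$. The syzygies of $u$-degree $1$, the least possible, are the $K[y]$-linear relations among the columns of the $n\times\binom n2$ matrix whose column $\{i,j\}$ has the entry $y_{ij}$ in row $i$, the entry $-y_{ji}$ in row $j$, and zeros elsewhere. The non-zero entries are distinct variables up to sign. So a set of columns is independent if and only if its edges can be assigned distinct endpoints.

Let $\Theta$ be an $n$-cycle with one chord. Its $n+1$ columns are dependent, while every proper subset of them is independent. Hence there is a non-zero multihomogeneous syzygy of $u$-degree $1$ whose edge degree is supported in $\Theta$, and therefore also a minimal one. The edge degree of any such syzygy involves all edges of $\Theta$, so its total degree is at least $n+2$.
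\end{ex}

\begin{re}
Our proof leaves two questions open. First, the constant $C$ comes from Higman's Lemma, and we obtain no explicit value for it, even for the $k$-factor model. Second, the proof bounds syzygies without producing a Gr\"obner basis in $S$. We do not know whether the ideal of the $k$-factor model has a finite equivariant Gr\"obner basis for $k\geq3$, as it does for $k=2$ \cite{BD}.
\end{re}

\end{document}
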